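# Long-range scattering for $N$ particles with time-dependent interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for any number of quantum particles in dimension $d\ge2$ whose smooth pair potentials decay like $|x|^{-\mu}$, $\mu>\sqrt3-1$, and depend arbitrarily on time. No smallness, periodicity or energy bound is assumed. The range of $\mu$ is that of Dereziński's theorem for time-independent potentials. The main step, valid for $\mu>1/2$, is that the driving cannot accelerate the particles indefinitely.

## 1. Introduction

We consider $N\ge2$ particles of masses $m_j$ in $\mathbb R^d$, $d\geq 2$, governed by
$$
i\partial_t\psi=H(t)\psi,\qquad H(t)=\tfrac12p^2+\sum_{j<k}V_{jk}(t,x_j-x_k).\tag{1.1}
$$
The configuration space is $X=\{\sum m_jx_j=0\}$, with inner product $\sum m_jx_j\cdot y_j$, and $p=-i\nabla$. The potentials are real, measurable in $t$, and satisfy
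$$
|\partial_y^\alpha V_{jk}(t,y)|\le C_\alpha\langle y\rangle^{-\mu-|\alpha|}\quad\text{for all }\alpha.\tag{1.2}
$$
We may assume $\mu\le1$. The propagator is denoted by $U(t,s)$.

For static potentials, every solution breaks up into bound clusters with constant relative velocities. The proofs begin by localizing the energy. A time-dependent interaction supplies energy, and this creates a new possibility. A cluster may eject a fast particle, which is absorbed by another cluster, which ejects a faster one, and so on forever. We show that this has probability zero, and deduce a complete description of the scattering channels.

### 1.1. Background and prior work

For static short-range potentials, completeness is due to Sigal and Soffer [SS], with a later proof by Graf [G]. The range $\mu>\sqrt3-1$ was reached by Enss [E] for three particles and by Dereziński [D] for all $N$.

For time-periodic potentials, the two-body problem was solved by Yajima [Y1], Howland [H] and, in the long-range case, Kitada and Yajima [KY]. Korotyaev [K] and Nakamura [N] treated three particles with rapidly decaying potentials. Møller and Skibsted [MS] developed the spectral theory for all $N$, and Skibsted [S] recently studied the subspace of states of finite asymptotic energy. Completeness without an energy condition has been a long-standing problem already for three particles with short-range forces; see [A]. For small potentials with general time dependence, see [Y2].

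Without periodicity there is no spectral definition of a bound state. Following Tao [T] and Liu and Soffer [LS], one uses weakly bound states, which spread sublinearly. Our starting point is the paper of Soffer, Stewart and Wu [SSW]. For two bodies in $\mathbb R^3$ and $\mu>1/2$, they split a solution of bounded energy into a Dollard wave and such a state.

### 1.2. Main results

**Theorem 1.1.** *Let $d\ge2$ and $\mu>1/2$. There is a vector $P^+$ of commuting self-adjoint operators on $L^2(X)$ such that, for every bounded continuous $g$,*
$$
\operatorname*{s-lim}_{t\to\infty}U(0,t)\,g(x/t)\,U(t,0)=g(P^+).
$$

In particular, no probability escapes to infinite velocity.

For a partition $a$ of the particles into clusters, write $X=X^a\oplus X_a$ for the internal and intercluster coordinates. Let $U^a$ be the internal propagator and $I_a$ the sum of the potentials between different clusters. Define the weakly bound states and the Dollard dynamics by
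$$
\mathcal H^a_{\rm wb}=\{\varphi\in L^2(X^a):\ \|1(|x^a|\ge\epsilon t)U^a(t,0)\varphi\|\to0\ \text{ for all }\epsilon>0\},
$$
$$
U_{a,D}(t)=U^a(t,0)\otimes\exp\Big(-i\int_0^t\big(\tfrac12p_a^2+I_a(s,sp_a)\big)\,ds\Big).
$$

**Theorem 1.2.** *Let $d\ge2$ and $\mu>\sqrt3-1$. For every $a$, the limit $\Omega_a=\operatorname*{s-lim}_{t\to\infty}U(0,t)U_{a,D}(t)$ exists on $\mathcal H^a_{\rm wb}\otimes L^2(X_a)$, and*
$$
L^2(X)=\bigoplus_a\operatorname{Ran}\Omega_a .
$$

The one-cluster partition is included, and contributes the weakly bound states of the whole system. In the periodic case we obtain completeness in its usual form.

**Corollary 1.3.** *Suppose in addition that the $V_{jk}$ are smooth and $1$-periodic in $t$, and that all their time derivatives satisfy (1.2). Then $\mathcal H^a_{\rm wb}$ is the closed span of the products of eigenvectors of the monodromy operators of the clusters.*

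**Remark 1.1.** These results cover smooth static pair potentials in a homogeneous electric field $E(t)=\ddot c(t)$ with $c$ bounded. Passing to the accelerated frame replaces $V(x)$ by $V(x+c(t))$. This includes the AC Stark problem with arbitrary masses and charges.

**Remark 1.2.** We use all spatial derivatives in (1.2), whereas [SSW] uses eight. We make no claim for $d=1$ or for potentials with local singularities.

### 1.3. Sketch of the proof

**Step 1. Reduce to a bound on the speed.** In Section 3 we derive the theorems from the absence of superballistic motion. This follows Dereziński's strategy, with a $t^\epsilon$ bound on momenta in place of energy localization.

**Step 2. Attach classical paths to amplitudes.** In Section 4 we show that two wave packets with a non-negligible transition amplitude are joined by a path obeying approximate conservation and convexity laws.

**Step 3. Remove aimed emissions.** Two fragments leaving a common point have angular momentum at most about $R^{1-\mu}$ at distance $R$. Their direction is therefore uncertain by $R^{\mu-1}$, while distant forces later deflect them by only $R^{-\mu}$. For $\mu>1/2$ they cannot be aimed at a target. In Section 5 we change the propagator slightly in norm so that aimed emissions are absent to all orders.

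**Step 4. Count the collisions.** A fragment might still correct its course by slower emissions, and a target might move into its way. In Section 6 we show, by induction on the size of a subsystem, that each path has only boundedly many breaks. This leaves a gap in the velocity scales, where Step 3 applies. In Section 7 we conclude that a change of speed must increase the number of fragments.

## 2. Notation and preliminary results

### 2.1. Notation

We write $x_{jk}=x_j-x_k$. For a set $S$ of particles, $m_S$ is its mass, $x_S$ its center of mass, $\operatorname{diam}_S$ its diameter, and $d_S=\min_{j\in S,k\notin S}|x_{jk}|$. For the full set, $d_S=\infty$. The space $X^S$ consists of the vectors in $X$ that vanish off $S$. For a partition $a$, the vector $x_a$ is obtained by averaging over each block. All averages are weighted by mass, and the same notation applies to velocities $\xi\in X$.

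We put $\mathbf D=\partial_t+i[H,\cdot\,]$. The function $\chi$ is a smooth even cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$.

There will be a large parameter $T$, and *negligible* means $O(T^{-\infty})$. We say that $Z\ge b$ *on* $\psi$ if $1(Z<b)\psi$ is negligible. Our wave functions have polynomially bounded Schwartz seminorms, so negligible errors remain negligible after differentiation or multiplication by polynomials.

We say that $Z=O(b)$ on $\psi$ if $\|Z^m\psi\|\le C_mb^m$ for all $m$. This implies $|Z|\le T^\epsilon b$ on $\psi$. The identity
$$
\mathbf D(Z^m)=\sum_{k\ge1}\tbinom mk(\operatorname{ad}_Z^{k-1}\mathbf DZ)Z^{m-k}\tag{2.1}
$$
shows that the evolution preserves this property if $\int\|\operatorname{ad}_Z^{k-1}\mathbf DZ\|\,dt\le C_kb^k$. An operator $\Theta$ preserves it if $\|\operatorname{ad}_Z^k\Theta\|\le C_kb^k$. We then say that $\Theta$ *moves $Z$ by $O(b)$*.

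**Constants and parameters.** In Sections 4–7 we decrease $\mu$ so that $1/2<\mu\le2/3$, and use the following.

| Parameter | Value | Role |
|---|---|---|
| $\zeta$ | $(\mu-\frac12)/10$ | gain from the uncertainty principle |
| $\gamma$ | sufficiently small relative to $\zeta$ | slack in cutoffs |
| $K$ | $T^{1/n}$, $n$ large | size of momenta |

Constants $C$ in exponents do not depend on $n$ or $\gamma$, unless we say so.

### 2.2. Preliminary results

For a set $S$ and $\eta\in X^S$ of sufficiently small norm, let
$$
f_\eta(x)=\sum_{j<k\in S}m_jm_k|x_{jk}|+\eta\cdot x .
$$
Let $\mathcal E$ consist of $0$ and the vectors with $\eta\cdot x=\pm c\,e\cdot x_{jk}$, where $j,k\in S$, $e$ is a coordinate vector, and $c$ is small and fixed. We regularize $f_\eta$ by a variant of the constructions in [G, D].

**Lemma 2.1.** *There is a smooth function $F_\eta(\ell,x)\geq0$ of $\ell>0$ and the internal coordinates of $S$, jointly convex and homogeneous of degree one, with these properties.*

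1. *$|F_\eta-f_\eta|\le C\ell$, and $|\partial^\alpha_{\ell,x}F_\eta|\le C_\alpha\ell^{1-|\alpha|}$ for $|\alpha|\ge1$.*
2. *$\nabla F_\eta$ is a convex combination of the vectors $\nabla[f_\eta(x_a)]$, over partitions $a$ of $S$ whose blocks have diameters at most $C\ell$ and mutual distances at least $\ell$.*
3. *$|\partial_y\nabla F_\eta|\le C\max_{j,k\in S}|y_{jk}|/(\ell+|x_{jk}|)$ for $y\in X$.*

*Proof.* Put $g_a=f_\eta(x_a)$. If $b$ is coarser than $a$, Jensen's inequality for each pair of blocks of $b$ gives
$$c|x_a-x_b|\le g_a-g_b\le C|x_a-x_b|.$$
Let $\rho_a=\Lambda^{|S|-|a|}$ with $\Lambda$ large, and let the $\omega_a$ be independent with a smooth density supported in $[0,1]$. Define
$$
F_\eta(\ell,x)=\mathbb E\max_a\big(g_a(x)+\ell(\rho_a+\omega_a)\big).
$$
Call $a$ active if it can attain the maximum. Comparison with the finest partition gives $|x-x_a|\le C\ell\rho_a$ for active $a$. Comparison with a partition that merges two blocks shows that their centers are at least $c\Lambda\ell\rho_a$ apart. This proves 2, and shows that $g_a$ is smooth where it is active.

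The weights in 2 are smooth functions, with bounded derivatives, of the numbers $(g_a-g_b)/\ell$ for active $a,b$. Since $|x_a-x_b|\le C\ell$, these numbers are bounded, and their derivatives along $y$ are bounded by the right side of 3. Differentiation gives 1 and 3. ∎

By 2, $(\nabla F_\eta)_{jk}=0$ when $j,k\in S$ and $|x_{jk}|<\ell$. The next lemma is a many-body counterpart of Bourgain's $t^\epsilon$ bound [B].

**Lemma 2.2.** *For $Q,T\ge1$, $|t-s|\le T$ and every $k$,*
$$\|1(2Q\le|p|\le4Q)\,U(t,s)\,1(|p|\le Q)\|^2\le C_kQ^{-k}T.$$

*Proof.* Call a function of $\xi$ flat if, for each pair $\alpha$, it is constant in the directions $X^\alpha$ near the subspace $X_\alpha$. For small $\ell$, the flat functions $(F_\eta-F_0)(\ell,\xi)$ approximate linear functions uniformly. Composing with them gives flat cutoffs and partitions of unity.

Let $\psi(s)$ be normalized with $|p|\le Q$. Put $\mathcal O=\{|\xi|>1\}$ and $w_\alpha=\langle x^\alpha\rangle^{-(1+\mu)/2}$. We prove by induction on $k$ that
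$$
\int\|w_\alpha\,g(p/Q)\psi\|^2dt\le C_{k,g}Q^{-k}T\quad\text{for all }\alpha\text{ and }g\in C_c^\infty(\mathcal O\setminus X_\alpha).
$$
The case $k=0$ is trivial. For flat $g\in C_c^\infty(\mathcal O)$, the pseudodifferential calculus gives
$$[V_\alpha,g]=Q^{-1}g_\alpha w_\alpha\,O(1)\,w_\alpha g_\alpha+O(Q^{-\infty}),\qquad g_\alpha\in C_c^\infty(\mathcal O\setminus X_\alpha).$$
Hence the case $k$ implies $\sup_t\|g\psi\|^2\le CQ^{-k-1}T$.

Suppose also that $e\cdot\xi^\alpha\ge c$ on $\operatorname{supp}g$. Differentiate the expectation of $g\,b(e\cdot x^\alpha)\,g$, where $b'=\langle\cdot\rangle^{-1-\mu}$. The kinetic term is at least $cQ\|w_\alpha g\psi\|^2-O(Q^{-\infty})$. The potential terms have the form displayed above, with slightly larger cutoffs. Integration and a partition of unity give the case $k+1$. The bound on $\sup_t\|g\psi\|$ proves the lemma. ∎

Summing over dyadic shells, we see that if $|p|\le Q$ on $\psi(s)$ and $Q\ge T^\epsilon$, then $|p|\le2Q$ on $\psi(t)$.

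**Lemma 2.3.** *On an interval $[s,s']$ of length at most $T$, let $u_i=F_{\eta_i}(\ell_i(t),x)$, $i=1,2$, where $\ell_i\ge\ell(t)\ge1$, $|\dot\ell_i|\le1$ and $|\ddot\ell_i|\le C/\ell$. Let $c_i(t)\in[0,C]$ be affine with $|\dot c_i|\le C/\ell$. Assume that the potentials between $S$ and its complement vanish for $|y|\le\ell(t)/C$. Put*
$$
\mathcal A=\sum_i(c_i\mathbf Du_i-\dot c_iu_i),\qquad
\kappa=T^\epsilon\Big[\int\big(\ell^{-1-\mu}+\textstyle\sum|\ddot\ell_i|\big)+Q\big(\int\ell^{-3}\big)^{1/3}+\max\ell^{-1}\Big].
$$
*If $\langle p\rangle=O(Q)$ on $\psi(s)$, with $T^\epsilon\le Q\le T$, then for all $b$*
$$
\|1(\mathcal A(s')\le b-\kappa)\psi(s')\|\le\|1(\mathcal A(s)\le b)\psi(s)\|+O(T^{-\infty}).
$$

*Proof.* We use commutator expansions as in [HSS]. We have $\mathbf D\mathcal A=\sum c_i\mathbf D^2u_i$ and
$$
\mathbf D^2u_i=(\dot\ell_i,p)\,\nabla^2_{\ell,x}F_{\eta_i}\,(\dot\ell_i,p)^{\mathsf T}+\ddot\ell_i\,\partial_\ell F_{\eta_i}-\tfrac14\Delta^2u_i-\nabla u_i\cdot\nabla V .
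$$
The first term is nonnegative, and the last involves only distances at least $\ell/C$. After adding to $\mathcal A$ a scalar of size $o(\kappa)$, we may therefore assume $P=\mathbf D\mathcal A\ge0$. Each $\operatorname{ad}_{\mathcal A}^kP$ is a second-order operator with coefficients $O(\ell^{-1-k})$.

Let $\hat{\mathcal A}=(\mathcal A-b)/\kappa$. For $|\tau|\le T^{\epsilon/2}$, the operator $e^{i\tau\hat{\mathcal A}}$ is a change of variables times a factor with bounded derivatives, and is bounded on each Sobolev space. Thus smooth cutoffs in $\hat{\mathcal A}$ preserve the momentum bound, up to negligible errors. By linearity it suffices to treat a state on which $\hat{\mathcal A}(s)\ge-1/4$.

Let $G$ decrease from $1$ to $0$ inside $(-1/2,-1/4)$, with $G'=-g^2$ and $g$ smooth. Expand $\mathbf DG(\hat{\mathcal A})+\kappa^{-1}gPg$ in commutators. The terms containing $P$ and $\operatorname{ad}_{\mathcal A}P$ cancel. The others have the form $\kappa^{-k-1}g_k(\hat{\mathcal A})\operatorname{ad}^k_{\mathcal A}P$, with $k\ge2$ and $\operatorname{supp}g_k\subset\operatorname{supp}g$. Each commutator gains $(\kappa\ell)^{-1}\le T^{-\epsilon}$. We may therefore insert on both sides a cutoff $G_1$ of the same kind, equal to one near $\operatorname{supp}G$. This gives
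$$
\tfrac d{dt}\langle G\rangle\le CT^\epsilon Q^2\kappa^{-3}\ell^{-3}\langle G_1\rangle+O(T^{-\infty}).
$$
Hence $\sup\langle G\rangle\le CT^{-\epsilon}\sup\langle G_1\rangle+O(T^{-\infty})$. Iteration proves the lemma. ∎

## 3. Existence and completeness of the Dollard wave operators

In this section we assume the following result, whose proof occupies the rest of the paper.

**Proposition 3.1.** *Let $d\ge2$, $\mu>1/2$ and $T_i=2^{2^i}$. For every Schwartz function $\psi$,*
$$\lim_{\Lambda\to\infty}\limsup_{i\to\infty}\|1(|x|>\Lambda T_i)U(T_i,0)\psi\|=0.$$

### 3.1. Outgoing states

Fix $\frac2{2+\mu}<\delta<\delta_1<\delta_2<1$ and a much smaller $\epsilon>0$. Put $u_\eta=F_\eta(t^\delta,x)$ and $Y_\eta=\mathbf Du_\eta-u_\eta/t$. Here $S$ is the full set, or a set whose interactions with its complement vanish for $|y|\le ct$.

A state is *outgoing at time $s$* if $|p|\le Cs^\epsilon$, $|x|\le Cs^{1+\epsilon}$ and $Y_\eta\ge-Cs^{\delta_1-1}$ on it, for all $\eta\in\mathcal E$, with $s$ as the large parameter. This property is preserved by multiplication by $V_{jk}$ and by cutoffs varying on scales at least $s^\delta$, since these move $Y_\eta$ by $O(s^{-\delta})$.

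**Lemma 3.2.** *(a) If $|p|\le Ct^\epsilon$ and $|x|\le t^\delta$ on a solution at some time in $[0,t^{1/2}]$, then the solution is outgoing at time $t$.*

*(b) If $\phi$ is outgoing at time $s$ and supported in $\{u_\eta\ge bs\}$, then*
$$\sup_{t\ge s}\|1(u_\eta/t\le b-Cs^{\delta_1-1})U(t,s)\phi\|=O(s^{-\infty}).$$

*Proof.* (a) The bounds on $p$ and $x$ follow from Lemma 2.2 and (2.1). Apply Lemma 2.3 on $[t^\delta,t]$, with $c_1(r)=r/t$, $c_2=0$, and $\ell_1$ the tangent line to $r^\delta$ at $t$. Initially $\mathcal A=O(t^{\delta-1+\epsilon})$, and finally $\mathcal A=Y_\eta$. The margin satisfies $\kappa\le t^{\delta_1-1}$, because $1-\delta(1+\mu)<\delta-1$ and $\frac13-\delta<\delta-1$.

(b) Apply Lemma 2.3 on dyadic subintervals of $[s,t]$ to $\mathcal A(r)=((t-r)\mathbf Du_\eta+u_\eta)/t$. The margins sum to $O(s^{\delta_1-1})$. We have $\mathcal A(t)=u_\eta/t$ and $\mathcal A(s)=(1-s/t)Y_\eta+u_\eta/s$.

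It remains to add the two lower bounds at time $s$. Iterated commutators with $k\ge2$ entries $Y_\eta$, $u_\eta/s$ are $O(s^{-1-(k-2)\delta})$. A smooth cutoff in $\mathcal A(s)$ at scale $s^{\delta_1-1}$ therefore preserves both lower bounds, with larger constants. Apply a cutoff to $\mathcal A(s)\le b-C's^{\delta_1-1}$ and take the expectation of $\mathcal A(s)$. For large $C'$, the resulting vector must be negligible. ∎

### 3.2. Proof of Theorem 1.1

Let $\psi(t)$ have Schwartz data, and put $\Pi_b(t)=1(u_\eta/t\ge b)$. By Lemma 3.2, the distribution of $u_\eta/t$ is stochastically increasing up to errors that tend to zero. It therefore converges on $[0,\infty]$.

If $b$ is not an atom of the limit, Lemma 3.2 gives $(1-\Pi_b(t))U(t,s)\Pi_b(s)\psi(s)\to0$, uniformly in $t\ge s\to\infty$. Since $\|\Pi_b(t)\psi(t)\|$ converges, $U(0,t)\Pi_b(t)\psi(t)$ is Cauchy. Thus the limit in the theorem exists for $g=g_0\circ f_\eta$ with $g_0\in C_0(\mathbb R)$. These functions generate $C_0(X)$, so the limits define a representation of $C_0(X)$. It is nondegenerate by Proposition 3.1. This defines $P^+$ and gives convergence for bounded continuous $g$. ∎

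We record a consequence. Let $G(t)=\chi(u_0/t^{\delta_2})$, and let $E$ be the projection onto zero internal asymptotic velocity of $S$. Lemma 3.2 gives $EU(0,s)(1-G(s))\psi(s)\to0$. Also $G(s)U(s,0)(1-E)\to0$ strongly. Since $0\le G\le1$, it follows that
$$
\operatorname*{s-lim}_{t\to\infty}U(0,t)G(t)U(t,0)=E.\tag{3.1}
$$
So a weakly bound cluster has size at most $t^{\delta_2}$, for every $\delta_2>2/(2+\mu)$, as in [D].

### 3.3. Proof of Theorem 1.2

Since $\mu>\sqrt3-1$, we can take $\delta_2<\mu$. Fix $a$ and $c>0$. Multiply each potential in $I_a$ by $1-\chi(|y|/c\langle t\rangle)$, and call their sum $W$. Let $H_1$ and $H_2$ be obtained from $H$ by replacing $I_a$ with $W(t,x)$ and $W(t,x_a)$ respectively. Denote their propagators by $U_1,U_2$. Let $\mathcal O$ be the set where $|y_{jk}|>2c$ for all $j,k$ in different clusters.

**From $U$ to $U_1$.** Fix $y_0\in\mathcal O$ and put $b_\eta=f_\eta(y_0)$, with $S$ the full set. For small $\alpha>0$, the compact set
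$$\{f_0\ge b_0-4\alpha,\ \ f_\eta\le b_\eta+4\alpha\ \text{ for all }\eta\in\mathcal E\}$$
lies in $\mathcal O$. Let $g\in C_c^\infty$ be supported where all $|f_\eta-b_\eta|<\alpha$. Let $G(t)$ be the indicator of the set where all $f_\eta(x/t)\le b_\eta+2\alpha$.

Put $t_0=s$, $t_{i+1}=t_i^2$ and
$$\phi_0=g(x/s)\psi(s),\qquad\phi_{i+1}=\chi_{i+1}U(t_{i+1},t_i)\,\Xi_i\phi_i.$$
Here $\Xi_i$ is a smooth cutoff to $|p|\le t_i^{2\epsilon}$, $|x|\le t_i^{1+2\epsilon}$. The function $\chi_i$ is a cutoff to $u_0/t_i\ge b_0-3\alpha+2^{-i}\alpha$, with transition width $2^{-i-2}\alpha$. By Lemma 3.2(a), $U(r,t_i)\phi_i$ is outgoing for $r\in[t_i,t_{i+1}]$, uniformly in $i$. By Lemma 3.2(b), $\phi_{i+1}=U(t_{i+1},t_i)\phi_i+O(t_i^{-\infty})$.

Up to $O(t_i^{-\infty})$, the source $(H-H_1)U(r,t_i)\phi_i$ is therefore a sum of outgoing states, each supported where some $u_\eta/r\ge b_\eta+3\alpha$. Duhamel's formula and Lemma 3.2(b) for $U_1$ give
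$$
\sup_{t\ge s}\|G(t)(U(t,s)-U_1(t,s))\phi_0\|=O(s^{-\infty}).
$$
By Theorem 1.1, $(1-G(t))U(t,s)\phi_0\to0$ uniformly in $t\ge s\to\infty$. Unitarity then lets us remove $G(t)$. Hence $U_1(0,t)U(t,0)$ converges on $\operatorname{Ran}1_{\mathcal O}(P^+)$. The same argument applies with $U$ and $U_1$ exchanged.

**From $U_1$ to $U_2$.** Now let $G(t)$ be the product of the cutoffs in (3.1) over the clusters $S\in a$. Lemma 3.2 and (3.1) hold for both dynamics, because $U_2$ is the tensor product of $U^a$ with an evolution on $X_a$ under an integrable force. We have $|H_1-H_2|\le Cr^{-1-\mu}|x^a|$ at time $r$.

Split $(H_1-H_2)U_1(r,0)\psi$ according to whether some cluster has $u_0\ge4r^{\delta_2}$. After application of $G(t)U_2(t,r)$, that part is $O(r^{-\infty})$. The other part has norm $O(r^{\delta_2-1-\mu})$. Hence
$$
\sup_{t\ge s}\|G(t)(U_1(t,s)-U_2(t,s))U_1(s,0)\psi\|=O(s^{\delta_2-\mu}).
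$$
By (3.1), $U_2(0,t)U_1(t,0)$ converges on the states of zero internal asymptotic velocity. Again the two dynamics can be exchanged.

**The intercluster motion.** On $X_a$, compare the potentials $W(t,x_a)$ and $W(t,tp_a)$. For either evolution, $\mathbf D(x_a-tp_a)=O(t^{-\mu})$. We also have the standard estimate (see [DG, Chapter 3])
$$\|(W(t,x_a)-W(t,tp_a))\phi\|\le Ct^{-1-\mu}(\|(x_a-tp_a)\phi\|+\|\phi\|).$$
Since $\mu>1/2$, Cook's method applies in both directions. For $p_a\in\mathcal O$, we have $W(t,tp_a)=I_a(t,tp_a)$ for large $t$.

Composing these limits, $\Omega_a$ maps $\mathcal H^a_{\rm wb}\otimes\operatorname{Ran}1_{\mathcal O}(p_a)$ unitarily onto $\operatorname{Ran}1_{\mathcal O\cap X_a}(P^+)$. Let $c\downarrow0$. As $a$ varies, the limiting sets $\mathcal O\cap X_a$ partition $X$. ∎

### 3.4. Proof of Corollary 1.3

By Theorem 1.1, $\mathcal H^a_{\rm wb}$ is the tensor product of the spaces for the individual clusters. So we consider one cluster. Eigenvectors of $U(1,0)$ are clearly weakly bound.

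We use the following theorem of [MS]; see also [A, (1.20)]. Let $\mathcal K=-i\partial_t+H(t)$ on $L^2(\mathbb R/\mathbb Z;L^2(X))$. There is a closed countable set $\Sigma$ such that, for $s>1/2$ and every compact interval $I$ disjoint from $\Sigma$,
$$\int\|\langle x\rangle^{-s}e^{-i\sigma\mathcal K}1_I(\mathcal K)\Phi\|^2d\sigma\le C\|\Phi\|^2 .$$

The space $\mathcal H_{\rm wb}$ reduces $U(1,0)$. If it has a continuous part, it contains a nonzero reducing subspace on which $U(1,0)=e^{-i\Lambda}$, with the spectrum of $\Lambda$ in such an $I$. For $\varphi\neq0$ in this subspace, take $\Phi(t)=U(t,0)e^{it\Lambda}\varphi$. Fubini's theorem gives $t$ and $\sigma$ with
$$\sum_{k\geq1}\|\langle x\rangle^{-s}U(t+k,0)e^{i\sigma\Lambda}\varphi\|^2<\infty.$$
By (3.1), the terms are at least $ck^{-2s\delta_2}$ for large $k$. This is a contradiction when $2s\delta_2<1$. ∎

## 4. Wave packets and routes

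In this section and the next, $n$ and an exponent $A$ are fixed, and $T\ge T_0(n,A)$. Times are integers in $[0,T]$. An amplitude is *visible* if its modulus is at least $T^{-A}$. Within proofs, $A$ may increase by an amount depending on $n$ and $A$.

### 4.1. Admissible pairs

Put $\|y\|_x^2=\sum|y_{jk}|^2\langle x_{jk}\rangle^{-3/2}$. For $z=(q,\xi)$ define
$$e_z(x)=c(x)\,\chi(100\|x-q\|_x)\,e^{i\xi\cdot x},$$
where $c(x)>0$ is chosen so that $\int|e_z(x)|^2dq=1$. With $dz=dq\,d\xi/(2\pi)^{\dim X}$, Plancherel's theorem gives
$$\int|e_z\rangle\langle e_z|\,dz=1.\tag{4.1}$$
We write $\Gamma_\Omega$ for this integral restricted to a set $\Omega$. On $e_z$ we have $x_{jk}-q_{jk}=O(\langle q_{jk}\rangle^{3/4})$ and $y\cdot(p-\xi)=O(\|y\|_q)$. In particular, $p_S-\xi_S=O(\langle d_S\rangle^{-3/4})$.

For a function $g$ on $X$, write $\dot g(z)=\nabla g(q)\cdot\xi$. Two points $z,z'$, at times differing by $h\ge0$, are *$M$-admissible* if the following hold.

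**(A1)** $|\xi|,|\xi'|\le M$ and $|q'_{jk}-q_{jk}|\le M(h+\langle q_{jk}\rangle^{3/4})$.

**(A2)** If $d_S(q)\ge M(h+1)$, then $|\xi_S'-\xi_S|\le Md_S(q)^{-1/3}$.

**(A3)** Let $\ell\ge1$ and $d_S(q)\ge M(h+\ell)$. Let each of $g,g'$ be $0$ or a function $F_\eta(\ell_1,\cdot)$ for $S$, with $\ell_1\ge\ell$. Then
$$
\dot g(z')\ge\dot g(z)-M\ell^{-1/6},\tag{4.2}
$$
$$
(g'-g)(q')-(g'-g)(q)\le h\big(\dot g'(z')-\dot g(z)+M\ell^{-1/6}\big)+M\rho.\tag{4.3}
$$
Here $\rho=\ell_*+\operatorname{diam}_{S'}(q)^{3/4}$, where $\ell_*$ is the largest scale used. The set $S'\subset S$ is any set such that the unregularized difference $g'-g$ depends only on its internal coordinates.

At the cost of replacing $M$ by $M^C$, we may use $q'$ in place of $q$ in the hypotheses and error terms. If $k$ consecutive pairs are $M$-admissible, the extreme points are $(kM)^C$-admissible. To see this, add the inequalities, using (4.2) to bound the intermediate terms in (4.3), and using $h^{3/4}\le h\ell^{-1/6}+\ell$.

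**Lemma 4.1.** *Let $K\le Q\le T$, $|\xi|\le Q$ and $|q|\le T^4$. If $\langle e_{z'},U(s',s)e_z\rangle$ is visible, then $|\xi'|\le5Q$ and the pair is $Q^C$-admissible. Moreover, (A2) holds with exponent $\mu$ in place of $1/3$.*

*Proof.* Lemma 2.2 bounds the momentum. Then (2.1), applied to the components of $x_{jk}-q_{jk}$, gives (A1).

Under the hypotheses of (A2) or (A3), the solution stays in $d_S\ge d_S(q)/2$. With negligible error we may remove the potentials between $S$ and its complement at distances below $d_S(q)/4$. The force on $S$ is then $O(d_S^{-1-\mu})$, and (2.1) gives (A2).

For (A3), first let $h\ge\ell$. Increase the scales of $g$ and $g'$ by the concave function
$$\varphi(t)=\big(\ell^{4/3}+(t-s)(s'-t)/h\big)^{3/4}-\ell,$$
which vanishes at both ends. We have $|\dot\varphi|+\int|\ddot\varphi|\le C\ell^{-1/3}$ and $\int(\ell+\varphi)^{-3/2}\le C\ell^{-1/6}$. Lemma 2.3 therefore applies with $\kappa\le Q^C\ell^{-1/6}$. For (4.2) use the weights $(1,0)$. For (4.3) use $((s'-t)/h,(t-s)/h)$.

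It remains to evaluate $\mathcal A$ on the packets. On the support of $e_z$, Lemma 2.1 gives $\|\nabla g\|_q\le C\ell^{-3/4}$ and $|\nabla g(x)-\nabla g(q)|\le C\ell^{-1/4}$. Further derivatives along $\nabla g$ gain $\ell^{-1}$. Thus $\mathcal A(s)$ differs on $e_z$ from its classical value by $O(Q\ell^{-1/4})$, with an additional $O(\rho/h)$ in the second case. The same holds at $z'$, and the inequalities follow.

If $h<\ell$, take $\varphi=0$ for (4.2). In this case (4.3) follows from (A1). ∎

### 4.2. Existence of routes

An *$M$-route* is a finite sequence of points, any two of which are $M$-admissible, whose times are nondecreasing and include every integer in an interval.

**Lemma 4.2.** *If $|\xi|\le K^3$, $|q|\le T^3$ and $\langle e_{z'},U(s',s)e_z\rangle$ is visible, there is a $K^C$-route from $z$ to $z'$. On it, (A2) holds with exponent $\mu$.*

*Proof.* Divide $[s,s']$ into at most $K$ nearly equal intervals, and insert (4.1) at the division points. By Lemma 2.2 and (2.1), we may restrict the integrals to a set of polynomial volume on which $|\xi|\le5K^3$. The amplitude is now a matrix element of a product of contractions.

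Delete from each kernel the values smaller than $T^{-A-C}$. For large $C$ this changes the amplitude by less than $T^{-A}/2$. Hence there is a sequence of points in which all consecutive amplitudes are visible.

Repeat inside each interval. After at most $2n$ rounds the intervals have length one. Any two points are then joined by at most $CnK$ visible amplitudes, and Lemma 4.1 applies to each. ∎

## 5. Removing aimed emissions

### 5.1. The filters

Let $\mathcal L\subset\mathbb R^N$ be the countable set obtained from the vectors $\delta_j/m_j-\delta_k/m_k$ by finitely many averagings over partitions. For $\lambda\in\mathcal L$, write $\lambda(\xi)=\sum m_j\lambda_j\xi_j$.

A *type* consists of the following data.

* A family of disjoint sets of particles, called *pieces*, with two distinguished pieces $J,J'$. We put $\mathbf r=x_J-x_{J'}$ and $\mathbf w=\xi_J-\xi_{J'}$.
* Two distinct coordinate vectors $e_1,e_2$. This is where $d\ge2$ is needed.
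* A function $\phi=\mathbf n(x)\cdot\lambda(\xi)$, where $\lambda\in\mathcal L$ is constant on each piece and zero elsewhere.
* A sign.

There are two allowed forms of $\mathbf n$. The first is $\mathbf n=e_2$, and then we put $\mathcal D=\infty$. The second is $\mathbf n=\mathsf A\lambda'(x)/\mathcal D$, where $\lambda'\in\mathcal L$ and $\mathcal D^2=\sum_{j,k\in\operatorname{supp}\lambda'}|x_{jk}|^2$. Here $\mathsf A$ is the projection onto the $(e_1,e_2)$-plane, possibly followed by a quarter turn.

Let $L$ generate the rotations of $\mathbf r$ in this plane, with $J$ and $J'$ translated rigidly and their common center fixed. Its spectrum is $\mathbb Z$. Let $\dot\phi$ be the derivative of $\phi$ when $\xi$ is rotated in this way, and put $\mathfrak a=e_1\cdot\mathbf r/e_1\cdot\mathbf w$.

Use the scales $R_m=\lceil K^{C_1}\rceil^{20^m}\le T$, with $C_1$ large depending on $\gamma$. Enumerate the types from zero, and give $R_m$ the type whose number is the exponent of $2$ in $m$. Every type then recurs periodically in $m$. For a scale $R$, set
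$$
\Lambda_1=R^{1/2},\quad\tau_1=R^{-1/2-\zeta},\qquad\Lambda_2=R^{1/2+2\zeta},\quad\tau_2=R^{-1/2-3\zeta}.
$$
For $i=1,2$, let $\pi$ be the product of smooth cutoffs to
$$
\begin{gathered}
|x|\le T^3,\quad|\xi|\le R^\gamma,\quad d_P\ge R^{1-\gamma}\text{ for all pieces }P,\quad\operatorname{diam}_{J\cup J'}\le R^{1+\gamma},\\
\mathcal D\ge R^{10},\quad|e_1\cdot\mathbf w|\ge R^{-\gamma},\quad|\dot\phi|\ge R^{-\gamma},\quad|\mathfrak a/R-(6i-4)|\le1.2,\quad|\phi|\le\tau_i .
\end{gathered}\tag{5.1}
$$
Distances are cut off pair by pair. Each cutoff equals one where its inequality holds, and vanishes where it fails by a factor $5/4$. Each $x$-derivative of $\pi$ costs at most $R^{-1+C\gamma}$, and each $\xi$-derivative at most $R^{C\gamma}/\tau_i$. The usual Weyl calculus therefore applies.

For a positive sign, the *filter* is
$$\Theta=\pi^w\,\chi(L/\Lambda_i).$$
For a negative sign it is the transpose of this operator. Define $\widetilde U(s',s)$ by inserting into $U(s',s)$ the factors $1-\Theta$, for both $i$ and every scale $R$, at all times in $4R\mathbb Z\cap(s,s']$. Simultaneous factors are taken in a fixed order. Because both signs occur, every statement below has a time-reversed version.

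### 5.2. The filtered dynamics is close to the true one

**Lemma 5.1.** *Suppose $\langle e_{z'},\Theta e_z\rangle$ or $\langle e_{z'},\pi^we_z\rangle$ is visible. Then $z,z'$ satisfy the support conditions of $\pi$, except the one on $|\phi|$, up to relative errors $o(1)$. If $|\xi|\le K^3$, then $|\xi'|\le2|\xi|+K$, the pair is $K^C$-admissible with $h=0$, and*
$$
|\xi'_S-\xi_S|\le K^C\big(\langle d_S\rangle^{-2/3}+\Lambda_i^{-1}1_{d_S\le R^{1+2\gamma}}\big).\tag{5.2}
$$

*Proof.* Up to a negligible operator, $\chi(L/\Lambda_i)$ is a superposition of rotations through angles at most $K/\Lambda_i$. They displace $J,J'$ by less than $R^{0.6}$. They change $p_S$ only if $S$ splits $J\cup J'$, which gives the last term of (5.2).

Commutators of $\pi^w$ with linear observables are derivatives of $\pi$. Apart from the cutoff in $|\xi|$, the symbol depends on $\xi$ only through the velocities of the pieces. So $\pi^w$ moves $x_{jk}$ by $O(R^{0.6})$ if some piece separates $j$ from $k$, and by $O(1)$ otherwise.

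Near $q$, translation of $S$ differentiates the cutoffs on $d_P$, $\operatorname{diam}_{J\cup J'}$ and $\mathfrak a$ only if $d_S\le R^{1+2\gamma}$, at cost $R^{-1+C\gamma}$. It differentiates $\mathbf n$ and $\mathcal D$ only if $d_S\le C\mathcal D$, at cost at most $R/\mathcal D$. This proves (5.2), (A1), (A2) and the support statement.

By Lemma 2.1, $|\nabla g(q')-\nabla g(q)|\le K^C\ell^{-1/4}$. Also, $\nabla g(q)\cdot\xi$ involves only velocities of sets with $d_P\ge\ell$. Hence (A3) follows from (A1) and (A2). ∎

**Lemma 5.2.** $\|\Theta\|\le R^{-\zeta/2+C\gamma}$.

*Proof.* If $\psi$ has angular modes $\psi_k$ with $|k|\le2\Lambda_i$, then
$$\|\pi^w\psi\|^2\le C\Lambda_i\sum_k\|\pi^w\psi_k\|^2=C'\Lambda_i\int_0^{2\pi}\|\pi^we^{i\vartheta L}\psi\|^2d\vartheta .$$
Up to a negligible operator, $(\pi^w)^2$ has a symbol supported in $\operatorname{supp}\pi$, with the same derivative bounds. The integral averages this symbol over rotations.

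On the support, the first angular derivative of $\phi$ has size at least $R^{-\gamma}/2$, and the second is $O(R^\gamma)$. Each orbit therefore meets the support in angular measure at most $R^{C\gamma}\tau_i$. The averaged symbol and all its derivatives gain this factor. The Calderón–Vaillancourt theorem gives $\|\Theta\|^2\le R^{C\gamma}\Lambda_i\tau_i$. ∎

Expanding the factors $1-\Theta$ writes $\widetilde U$ as a sum of products of propagators and filters. We call these products *words*.

**Proposition 5.3.** *For fixed $k$, the sum of the words with at least $k$ filters has norm $O(K^{-k})$. In particular, $\|\widetilde U-U\|\le C/K$. The same holds for any subcollection of the factors.*

*Proof.* For a scale $R$, let $\Omega$ be the set where
$$|q|\le T^4,\quad|\xi|\le R^{2\gamma},\quad d_J,d_{J'}\ge R^{1-2\gamma},\quad\operatorname{diam}_{J\cup J'}\le R^{1+2\gamma},\quad|\mathbf w|\ge R^{-2\gamma}.$$
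By Lemma 5.1, $\Theta-\Gamma_\Omega\Theta\Gamma_\Omega$ is negligible.

Take $S$ to be the full set and $\ell=R^{1/2}$. Divide $\Omega$ into $CR^{5\gamma}$ sets $\Omega_b$ on which $\dot F_0$ varies by at most $R^{-3\gamma}$. Suppose $z,z'\in\Omega_b$ have a visible amplitude for $U$ over a time $h$. Choose $\eta\cdot x=c\,e\cdot\mathbf r$, where $e$ is the direction of $\mathbf w(z)$. Since $J$ and $J'$ are isolated, the construction in Lemma 2.1 gives $F_\eta=F_0+\eta\cdot x$ near both points. Apply (4.3) with $g=F_\eta$ and $g'=F_0$:
$$h\big(c|\mathbf w|-R^{-3\gamma}-R^{C\gamma-1/12}\big)\le CR^{1+2\gamma}.$$
Thus $\Gamma_{\Omega_b}U(t,s)\Gamma_{\Omega_b}$ is negligible for $|t-s|\ge CR^{1+4\gamma}$. Schur's test and summation over $b$ give
$$\sum_{t\in4R\mathbb Z\cap[0,T]}\|\Gamma_\Omega U(t,0)\psi\|^2\le CR^{14\gamma}\|\psi\|^2.$$

Let $\mathcal T\psi=(R^{-7\gamma}\Gamma_\Omega U(t,0)\psi)$, indexed by all the factors. Then $\|\mathcal T\|\le C_n$. By dyadic decomposition, the strictly triangular part $\mathcal G$ of $\mathcal T\mathcal T^*$ has norm at most $C_n\log T$. The diagonal operator $\mathcal B=(R^{14\gamma}\Theta)$ has norm at most $K^{-2}$, by Lemma 5.2. Up to unitary factors and negligible errors, the words with $k$ filters sum to $(-1)^k\mathcal T^*\mathcal B(\mathcal G\mathcal B)^{k-1}\mathcal T$. The geometric series proves the proposition. ∎

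A visible amplitude of $\widetilde U$ therefore comes from a word of bounded length. Insert (4.1) between its factors and apply Lemmas 4.2 and 5.1. We obtain a constant $C_2$ with the following property.

**(R)** *If $|\xi|\le K^2$ and $|q|\le T^2$, then a visible amplitude of $\widetilde U$, or of a word of bounded length, yields a $K^{C_2}$-route. Moreover $|\xi'|\le C_{n,A}(|\xi|+K)$.*

The words here may also contain factors $\pi^w$, and propagators for any potentials satisfying (1.2). We take $C_1\geq2C_2/\gamma$.

### 5.3. The effect of the filters

**Proposition 5.4.** *Let $R$ be a scale of positive type, and put $M=R^{\gamma/2}$. Let $z$ be as in (R), and let $s'\ge s+R^3$. Suppose that on every $K^{C_2}$-route from $(s,z)$ to $(s',z')$, at all ages $h=t-s\in[R^{1/4},R^3]$,*
$$
d_P\ge h/M\ \text{ for all pieces},\qquad\operatorname{diam}_{J\cup J'}\le Mh,\qquad\mathcal D\ge R^{11},\tag{5.3}
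$$
$$
|e_1\cdot\mathbf w|\ge1/M,\qquad|\dot\phi|\ge1/M,\qquad|\mathfrak a-h|\le h/100.\tag{5.4}
$$
*Suppose also that $|\phi|\le R^{-2/3}$ at age $R^3$ on every such route. Then $\langle e_{z'},\widetilde U(s',s)e_z\rangle$ is not visible.*

*Proof.* There is a time $t_*\in4R\mathbb Z$ whose age lies in $[R,3R]$ or in $[7R,9R]$. Let $\Theta$ be the filter at $t_*$, with $i=1$ or $i=2$ respectively. Expand all the other factors. By Proposition 5.3, it suffices to show that $\langle e_{z'},W_2(1-\Theta)W_1e_z\rangle$ is negligible for all words $W_1,W_2$ of bounded length.

By (5.4) and Lemma 5.1, at most one other filter of scale $R$ contributes at ages in $[R^{1/4},R^3]$. It is a later filter with index $2$ if $i=1$, and an earlier filter with index $1$ if $i=2$. Write
$$1-\Theta=(1-\pi^w)+\pi^w\big(1-\chi(L/\Lambda_i)\big).$$

**The first term.** A visible amplitude would give a route through a point $y$, just after this factor, for which $(1-\pi^w)e_y$ is not negligible. Follow the route from $y$ to age $R^3$. Between filters, divide time into $R^{C\gamma}$ intervals on which (A2) applies with exponent $\mu$. At filters use (5.2). The velocities of the pieces change by at most
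$$R^{C\gamma}\big(R^{-\mu}+\Lambda_2^{-1}1_{i=1}\big)\le\tau_iR^{-\zeta/2}.$$
Indeed, the last term of (5.2) vanishes for smaller scales and is at most $R^{-10}$ for larger ones. Also $\mathbf n$ changes by at most $R^{-2}$. So $|\phi(y)|\le C\tau_iR^{-\zeta/2}$. With (5.3) and (5.4), this places the packet $e_y$ well inside $\{\pi=1\}$. Then $(1-\pi^w)e_y$ is negligible, a contradiction.

**The second term.** Between age $R^{1/4}$ and time $t_*$, cut off the potentials joining $J$ or $J'$ to its complement below distance $hR^{-\gamma}$. This changes the amplitude negligibly. To see this, telescope in unit time steps and insert (4.1). The two propagators agree, up to negligible errors, on packets satisfying (5.3), and the other packets lie on no route. For the same reason, we may cut off the symbols of the intervening filters to the region where the first two conditions of (5.3) hold up to a factor $2$.

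We claim that, after these changes, $L=O(\Lambda_iR^{-\zeta/2})$ on $W_1e_z$. By (A1) and (5.3), the wave function has $|p|\le K^3$ and $|\mathbf r|\le R^{C\gamma}h$ at age $h\ge R^{1/4}$. So $L=O(R^{1/3})$ at age $R^{1/4}$. In this region the $k$-th angular derivative of the potential is $O(h^{-\mu}R^{Ck\gamma})$. By (2.1), the propagators move $L$ by $O(R^{1-\mu+C\gamma})$, and $1-\mu=\frac12-10\zeta$.

For the filters, $\operatorname{ad}_L$ acts on symbols as the angular derivative. There are three cases.

* A filter of smaller scale rotates a set lying inside $J$, inside $J'$, or outside both. That rotation commutes with $L$, and the symbol moves $L$ by $O(R^{1/10})$.
* For a filter of larger scale, $J\cup J'$ lies inside one piece or outside all pieces. Its rotation commutes with $L$, and its symbol moves $L$ by $O(1)$.
* If $i=2$, the earlier filter of scale $R$ moves $L$ by $O(R^{C\gamma}/\tau_1)=O(\Lambda_2R^{-\zeta/2})$.

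This proves the claim. Hence $(1-\chi(L/\Lambda_i))W_1e_z$ is negligible. ∎

## 6. Broken lines

Broken-line descriptions of static many-body propagation go back to Vasy [V]. Here we also need to bound the number of breaks.

### 6.1. Set-up

Choose $n=n(T)\to\infty$ so slowly that $n\le\sqrt{\log T}$, that $C_{n,n}=K^{o(1)}$, and that Sections 4 and 5 apply with $A=n$. Fix a nonprincipal ultrafilter on $\{T_i\}$. From now on numbers, times and points are sequences indexed by $T$. A statement holds if it holds on a set in the ultrafilter.

A number is *moderate* if its modulus is at most $T^\epsilon$ for every fixed $\epsilon>0$, and *large* otherwise. It is *tiny* if its modulus is at most $T^{-\epsilon}$ for some fixed $\epsilon>0$. We write $a\lesssim b$ if $a/b$ is moderate, $a\ll b$ if $a/b$ is tiny, and $a\approx b$ if $a-b$ is tiny. A *route* now means a $K^C$-route for some fixed $C$. All these constants are bounded by the moderate number $K^{\sqrt n}$.

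We use the following principle, which is proved by selecting near-maximizers.

**(U)** *If every selection from a sequence of sets of nonnegative numbers is moderate, or every selection is tiny, then so is the sequence of suprema.*

A *link* is a pair of points whose $\widetilde U$-amplitude is at least $T^{-A}$ for some fixed $A$. A *chain* is a sequence of consecutive links, of length independent of $T$. All our chains are parts of chains that start at time $0$ with $|z|\le K$. Their vertices therefore satisfy the hypotheses of (R), and every link carries a route.

A link can be refined in two ways.

* By (4.1), we can insert a vertex at any time.
* If one end lies in a set $\Omega$ and the other does not, we can *bisect*. This produces two consecutive vertices, at most one time unit apart, with exactly one in $\Omega$. To obtain them, telescope $\langle e_{z'},\widetilde U(s',t)\Gamma_\Omega\widetilde U(t,s)e_z\rangle$ in $t$.

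At a point $z$, the *clumps* are the classes of the relation $|q_{jk}|\lesssim1$. Put $v_j=\xi_C$, where $C$ is the clump of $j$. A set $S$ is *cold* at $z$ if $v_j\approx v_k$ for all $j,k\in S$, and *hot* otherwise. A point of a route is *inner* if its time distance from both ends is large.

A set $S$ is *free* on a link over $[s,s']$ if there is a moderate $M$ such that
$$\min(t-s,s'-t)\le M(1+d_S)\quad\text{on all routes between its ends.}$$
A link is *straight for $S$* if its duration is moderate, or if $S$ is a disjoint union of free sets, each cold at all inner points of all routes. Routes can be concatenated, so both properties pass to the links of a refinement. Unions and intersections of free sets are free.

Suppose $S$ is free. Divide time into moderately many intervals on which the hypotheses of (A2) and (A3) hold. We obtain a moderate $M$ such that, for any two points of a route at time distance at least $M\ell$ from the ends,
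$$
\text{(4.2) and (4.3) hold, and }\ |\xi'_S-\xi_S|\le M\ell^{-1/3}.\tag{6.1}
$$

At an inner point, choose $\ell$ above the diameters of the clumps and well below their distances. Then $\dot F_\eta=B+\eta\cdot v$, where $B=\dot F_0$ does not depend on $\ell$ and
$$|B|\le C\max_{j,k\in S}|v_{jk}|.$$
Taking $\ell$ large in (6.1) shows that $B+\eta\cdot v$ is nondecreasing at inner points, up to tiny errors.

Call a vertex *calm* if $\operatorname{diam}_S$ is moderate there, or if it is an inner point at which $S$ is cold.

**Lemma 6.1.** *Let $S$ be free on a link, and refine the link. Between two consecutive calm vertices, $S$ is cold at all inner points of all routes.*

*Proof.* We show that $B+\eta\cdot v$ is nonnegative, up to a tiny error, after a calm vertex. If that vertex is inner and cold, this is monotonicity. Otherwise apply (4.3), with $g=0$ and $g'=F_\eta\geq0$, between the ages $h^{1/2}$ and $h$, with a large $\ell\le h^{1/4}$. At the earlier point $F_\eta\lesssim h^{1/2}$, and the bound follows.

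Time reversal gives the opposite bound before a calm vertex. So $B+\eta\cdot v\approx0$ for all $\eta\in\mathcal E$, which means that $S$ is cold. ∎

By (6.1), the velocities $v_j$, $j\in S$, are constant up to tiny errors at the inner points of a route of a straight link.

**Lemma 6.2.** *For two points of such a route at a large time distance $h$, and $j,k\in S$,*
$$|q'_{jk}-q_{jk}-hv_{jk}|\ll h+|q_{jk}|.$$

*Proof.* Discard a time $h^{1/2}$ at each end, and take $\ell=h^{1/4}$. The blocks in Lemma 2.1 are then unions of clumps inside the cold sets. These sets are at distances $\gtrsim h^{1/2}$ from each other. Hence $\dot F_\eta\approx\dot F_0+\eta\cdot v$, uniformly by (U).

Cut the interval whenever $\dot F_0$ has increased by $h^{-1/100}$. There are $\lesssim h^{1/100}$ cuts. Use (A1) for the last step before each cut. On the remaining intervals use (4.3), with $g=F_0$, $g'=F_\eta$ and $\eta\cdot x=\pm c\,e\cdot x_{jk}$. Summation gives the result. ∎

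### 6.2. Fragments do not meet again

Consider a chain that is straight for $S$, with $d_S$ large at every vertex. Insert a midpoint into every link of large duration. On each such link, $v$ is then the same for all routes, up to tiny errors.

A *node* is a maximal run of vertices joined by links of moderate duration. The clumps are the same throughout a node. By (A2), the clump averages of the incoming and outgoing velocities both agree with $v$ at the node. Divide each clump of $S$ into *pieces* according to the outgoing velocities, identified up to tiny errors.

**Lemma 6.3.** *At a node, let $\lambda\in\mathcal L$ be supported in $S$ and constant on the pieces. Let $v$ be the outgoing velocity. Suppose that either*

1. *$\lambda(v)\approx0$, or*
2. *for some large $h_*$, we have $\lambda(q)/h_*\approx-\lambda(v)\not\approx0$ and $\operatorname{diam}_{\operatorname{supp}\lambda}\lesssim h_*$.*

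*Then $\lambda$ is constant on every clump.*

*Proof.* Suppose $\lambda$ takes different values on two pieces $J,J'$ of one clump. Their relative velocity satisfies $\mathbf w\not\approx0$. Choose $e_1$ with $e_1\cdot\mathbf w\not\approx0$. Write $\perp$ for projection onto the $(e_1,e_2)$-plane followed by a quarter turn. The angular derivative of $\lambda(\xi)$ is a fixed nonzero multiple of $\mathbf w^\perp$.

We choose $\phi$ with $\phi\approx0$ and $\dot\phi\not\approx0$. In case 1, take $\phi=e_2\cdot\lambda(\xi)$. In case 2, put $Y=\lambda(x)/\mathcal D$, and choose $e_2$ so that $Y^\perp\not\approx0$. If $Y^\perp\cdot\mathbf w^\perp\not\approx0$, take $\phi=Y^\perp\cdot\lambda(\xi)$. Otherwise take $\phi=Y^\perp\cdot\mathbf w^\perp$. Each choice defines a type of positive sign.

Insert a vertex after the node, at a large age that is tiny compared with the distances between clumps. The pieces are free on the shortened link. Consider its $K^{C_2}$-routes, at large ages $h$ below a sufficiently small large number $h_0$. By (6.1) and Lemma 6.2,
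$$d_P\gtrsim h,\quad\operatorname{diam}_{J\cup J'}\lesssim h,\quad\mathcal D\geq h_0,\quad|e_1\cdot\mathbf w|\gtrsim1,\quad|\dot\phi|\gtrsim1,\quad|\mathfrak a-h|\le h/100,\quad|\phi|\lesssim h^{-1/3}.$$
By (U), there is one moderate $M$ such that these hold with constant $M$ for all $h\in[M,h_0]$. Since the type recurs periodically, it has a moderate scale $R\ge M^{10/\gamma}$. Proposition 5.4 now says that the shortened link is not visible, a contradiction. ∎

Let $\mathcal N_i\subset\mathbb R^S$ consist of the functions that are constant on the pieces at node $i$ and have average zero on each clump there.

**Proposition 6.4.** *Let $i<i'$. Suppose that $v_j\approx v_k$ on the link ending at node $i'$, or that $|q_{jk}|$ at node $i'$ is tiny compared with the duration of that link. Then $\epsilon_j=\epsilon_k$ for all $\epsilon\in\mathcal N_i$. Consequently, $v$ changes at no more than $N^2$ nodes.*

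*Proof.* We use induction on $i'$. Let $\mathbf u=v_{jk}$ on the link ending at $i'$, and let $t_l$ be the time of node $l$. Put $\lambda^{i'}=\delta_j/m_j-\delta_k/m_k$. For $l<i'$, let $\lambda^l$ be the average of $\lambda^{l+1}$ over the pieces at node $l$.

We work backwards in $l$. Suppose $\lambda^{l+1}(v)\approx\mathbf u$ on the link leaving node $l$. Averaging over pieces preserves this relation. If $\mathbf u\not\approx0$, Lemma 6.2 and (A1), applied along the later links, give at node $l$
$$\lambda^l(q)/(t_{i'}-t_l)\approx-\mathbf u,\qquad\operatorname{diam}_{\operatorname{supp}\lambda^l}\lesssim t_{i'}-t_l .$$
In either case, Lemma 6.3 shows that $\lambda^l$ is constant on the clumps at node $l$. Conservation of the clump velocities then gives $\lambda^l(v)\approx\mathbf u$ on the incoming link, and we can continue.

By the induction hypothesis, $\epsilon$ is constant on the clumps at all nodes strictly between $i$ and $i'$. Averaging is self-adjoint for the mass-weighted pairing, so
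$$\epsilon_j-\epsilon_k=\lambda^{i'}(\epsilon)=\lambda^i(\epsilon)=0.$$

Thus two particles that leave a clump in different pieces never share a clump again. By time reversal, each pair also enters a common clump with different velocities at most once. At all other nodes $v$ is unchanged. ∎

### 6.3. Existence of straight refinements

**Proposition 6.5.** *A link on which $S$ is free has a refinement that is straight for $S$.*

*Proof.* We use induction on $|S|$. The case $|S|=1$ is trivial, and we may assume that the duration is large.

First we describe a *short step*. Suppose $\operatorname{diam}_S$ is large at a vertex. By (A1), the intersections of $S$ with the clumps are free on a sufficiently short adjacent link of large duration. They are proper subsets, so this link has a straight refinement.

Taking short steps where necessary, we may assume that each end of the remaining link is calm or inner. We move the left end forward until it is calm, and then move the right end backward in the same way. Lemma 6.1 handles whatever remains.

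**A step from a hot inner vertex $y$.** Let $w=\max_{j,k\in S}|v_{jk}|$ at $y$. There are a coordinate vector $e$ and a proper splitting $S=S_1\cup S_2$ with $e\cdot v_{jk}\ge w/(Nd)$ for $j\in S_1$, $k\in S_2$. Let $c_0$ be a small constant. Choose a moderate $\ell$, exceeding the diameters of the clumps at $y$, with $M\ell^{-1/6}\le c_0^2w$. Put $\beta=\sum_{\eta\in\mathcal E}\dot F_\eta$ at scale $\ell$.

Insert a vertex at time distance $\lceil M\ell\rceil$ from the right end. If $\beta\le\beta(y)+c_0w$ there, call it $y_1=y_2$. Otherwise bisect with respect to this inequality, obtaining $y_1,y_2$. By (4.2), $\beta(y_1)\le\beta(y)+2c_0w$. In the second case we also have $\beta(y_2)\ge\beta(y)+c_0w/2$.

By (4.2), each $\dot F_\eta$ stays within $Cc_0w$ of its initial value on every route from $y$ to $y_1$. Then (4.3) gives, for any two points of the route and $j\in S_1$, $k\in S_2$,
$$
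e\cdot(q'_{jk}-q_{jk})\ge\frac{hw}{2Nd}-M'\big(\ell+\langle q_{jk}\rangle^{3/4}\big).\tag{6.2}
$$
Here $M'$ is moderate, and the error may be evaluated at either point.

For each pair whose $e\cdot q_{jk}$ is negative at $y$ and positive at $y_1$, bisect with respect to the sign. For each pair, every resulting link of large duration then follows a vertex with $e\cdot q_{jk}\ge0$ or precedes one with $e\cdot q_{jk}\le0$. By (6.2), the time distance from that vertex is $\lesssim1+|q_{jk}|$. So $S_1$ and $S_2$ are free on all these links, and the induction hypothesis straightens them.

If $y_2$ is at moderate time distance from the right end, we are done. If $\operatorname{diam}_S$ is moderate at $y_2$, then $y_2$ is calm. Otherwise take a short step to an inner vertex $y'$. Apply (4.3) from $y_2$ to $y'$, with $g=F_\eta(\ell,\cdot)$ and $g'=F_\eta(\ell',\cdot)$, where $\ell'\geq\ell$ is moderate and exceeds the diameters of the clumps at $y'$. Summing over $\eta$ gives
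$$B(y')\ge B(y)+cw.\tag{6.3}$$
If $y'$ is hot, repeat the step.

**Termination.** At each stage the chain already constructed is straight. By Proposition 6.4, it carries at most $N^2+1$ velocity vectors. The velocities at the vertices $y'$ are clump averages of these. So $w$ takes a bounded number of values, up to tiny errors.

For a given value $w$, we have $|B|\le Cw$ at the corresponding vertices. Since $B$ is nondecreasing, (6.3) allows only boundedly many such vertices. The process therefore stops. ∎

## 7. Absence of superballistic motion

Call a partition $a$ of all the particles *$\sigma$-separated* at $(t,z)$ if its blocks satisfy $d_S\ge\sigma t$ and $|\xi_S-\xi_{S'}|\ge\sigma$ for $S\ne S'$.

**Lemma 7.1.** *Consider a chain $z_0,z,z'$ at the times $0$, $s=T^{1/2}$ and $T$, with $|z_0|\le K$. Let $a$ be $\sigma$-separated at $z$, with $1/\sigma$ moderate. Then one of the following holds.*

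1. *A partition with more blocks than $a$ is $\sigma'$-separated at $z'$, with $1/\sigma'$ moderate.*
2. *$q'/T\approx\xi_a'\approx\xi_a$.*

*Proof.* The full set is free, so we can straighten the chain. Its first node is a single clump. Let $\Delta_i$ be the outgoing velocity at node $i$ minus its clump average. Up to tiny errors, the components of $\Delta_i$ lie in $\mathcal N_i$. By Proposition 6.4, they are constant on all later clumps. Hence the velocity leaving node $i$ is $\approx\sum_{l\le i}\Delta_l$.

For $t\in\{s,T\}$, let $I(t)$ be the set of nodes with $t_i<t$ and $t-t_i\gtrsim t$. Put $v(t)=\sum_{I(t)}\Delta_i$. Lemma 6.2 gives
$$q(t)/t\approx\sum_{i\in I(t)}(1-t_i/t)\Delta_i .$$
By (A2), $\xi_S\approx v_S(t)$ whenever $d_S\gtrsim t$ at time $t$.

Apply Proposition 6.4 at the first node after $I(t)$. It shows that the following are equivalent:

* $(\Delta_i)_{jk}\approx0$ for all $i\in I(t)$;
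* $v_{jk}(t)\approx0$;
* $|q_{jk}(t)|\ll t$.

Let $b(t)$ be the partition they define. Then $b(T)$ refines $b(s)$, which refines $a$. If $b(T)\ne a$, the partition $b(T)$ gives alternative 1.

Suppose $b(T)=a$, and let $i\in I(T)\setminus I(s)$. By Proposition 6.4, each clump at node $i$ lies in a block of $b(s)=b(T)$. So $\Delta_i$ is constant on each clump and has average zero there, which gives $\Delta_i\approx0$. Therefore $q'/T\approx v(T)\approx v(s)\approx\xi_a$, and alternative 2 holds. ∎

*Proof of Proposition 3.1.* We construct thresholds $\sigma_1\ge\dots\ge\sigma_N$ with
$$\sigma_k(T_i)=T_i^{-o(1)},\qquad\sigma_k(T_{i+1})\le\tfrac12\sigma_k(T_i).$$
Start with $\sigma_1(T_i)=2^{-i}$, and fix a large constant $A$. Given $\sigma_k$, consider all triples $z_0,z,z'$ at the times $0,T_i,T=T_{i+1}$, with $|z_0|\le K$ and amplitudes at least $T^{-A}$. Consider all $k$-block partitions $a$ that are $\sigma_k(T_i)$-separated at $z$, but for which the following fails:
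$$
a\text{ is }\tfrac12\sigma_k(T_i)\text{-separated at }z',\quad\text{and}\quad\max(|q'|/T,|\xi'_a|)\le|\xi_a|+2^{-i-1}.\tag{7.1}
$$
For each, take the best separation at $z'$ among partitions with more than $k$ blocks. Lemma 7.1 holds for every ultrafilter, so the infimum of these separations is at least $T^{-o(1)}$. Choose $\sigma_{k+1}$ below this infimum for large $i$, with the required monotonicity. This is possible because $2^{-i}=T_i^{-o(1)}$. For $k=N$, the lemma shows that (7.1) always holds for large $i$.

At time $T_i$, let $\nu(z)$ be the largest $k$ for which some $k$-block partition is $\sigma_k(T_i)$-separated. Put $\mathsf v(z)=\max(|q|/T_i,\min|\xi_a|)$, with the minimum taken over these partitions. For every triple as above and large $i$,
$$
\nu(z')\ge\nu(z),\qquad\text{and}\qquad\nu(z')=\nu(z)\ \Longrightarrow\ \mathsf v(z')\le\mathsf v(z)+2^{-i-1}.\tag{7.2}
$$

Let $\|\psi\|=1$, and let $\mathbb P_i$ be the probability measure $|\langle e_z,\psi(T_i)\rangle|^2dz$. Let $\Omega_i$ be either
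$$\{\nu<k\}\qquad\text{or}\qquad\{\nu<k\}\cup\{\nu=k,\ \mathsf v>\Lambda-2^{-i}\}.$$
By (7.2), no triple passes from the complement of $\Omega_i$ into $\Omega_{i+1}$. Insert (4.1) at the three times and replace $U$ by $\widetilde U$. Up to negligible errors, all the integrals are over sets of polynomial volume. If $A$ is large, Proposition 5.3 gives
$$
\mathbb P_{i+1}(\Omega_{i+1})^{1/2}\le\mathbb P_i(\Omega_i)^{1/2}+C/K(T_{i+1}).
$$
The errors are summable and independent of $\Lambda$, since $K\ge e^{\sqrt{\log T}}$.

The first choice of $\Omega_i$ shows that $\mathbb P_i(\nu<k)$ converges. Subtracting this from the inequality for the second choice gives
$$
\limsup_{j\to\infty}\mathbb P_j(\nu=k,\ \mathsf v>\Lambda)\le\mathbb P_i(\mathsf v>\Lambda-1)+o_{i\to\infty}(1),
$$
uniformly in $\Lambda$. Sum over $k$, let $\Lambda\to\infty$, and then let $i\to\infty$. This shows that $|q|/T_j$ is tight under $\mathbb P_j$. Since $|x|\le C\langle q\rangle$ on the support of $e_z$, Proposition 3.1 follows. ∎

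This completes the proofs of Theorems 1.1 and 1.2 and Corollary 1.3.
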